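\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examples}[thm]{Example}
\newtheorem{construct}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\Oi}{\mathcal O_\infty}
\newcommand{\ind}[1]{\langle #1\rangle}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Stable homotopy classification of nuclear $C^*$-algebras]{The stable homotopy classification of nuclear $\Oi$-stable $C^*$-algebras}
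\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We compute the homotopy classes of $*$-homomorphisms from the suspension of a separable nuclear $C^*$-algebra to any separable $C^*$-algebra of the form $B\otimes\Oi\otimes\cK$. For nuclear $A$ and $B$ it follows that $SA\otimes\Oi$ and $SB\otimes\Oi$ are homotopy equivalent exactly when the compactly contained ideals of $A$ and of $B$ form isomorphic ind-objects of Kasparov's category. Every sequence of nuclear algebras in that category occurs, and the constant sequences give back $KK$-theory.
\end{abstract}

\maketitle

\section{Introduction}

This article determines how the ordinary homotopy theory of nuclear $C^*$-algebras is related to Kasparov's $KK$-theory once the algebras are tensored with the Cuntz algebra $\Oi$. All $C^*$-algebras other than multiplier algebras are separable. We write $[A,B]$ for homotopy classes of $*$-homomorphisms, $\cK$ for the compact operators, and $SA=C_0(\R)\otimes A$. The classical link between the two theories is the following.

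\begin{thm}[Cuntz \cite{Cuntz}]
If $qA$ is the kernel of the fold map $A*A\to A$, then $KK(A,B)\cong[qA,B\otimes\cK]$.
\end{thm}

Joachim and Johnson \cite{JJ} read $qA$ and $B\otimes\cK$ as a cofibrant and a fibrant replacement. This led them to a model structure on a category of locally convex algebras, which was corrected and made equivariant in \cite{DJ}; see \cite{BJM} for another model. These constructions invert the $KK$-equivalences by design. They leave open what the homotopy classes between given $C^*$-algebras are, and when two given algebras are stably homotopy equivalent.

Suspending and tensoring with $\cK$ does not reduce these questions to $KK$-theory. For functions on finite complexes the answer is governed by connective $K$-theory \cite{DM}, which persists after tensoring with a UHF algebra \cite{DadUHF}. We therefore tensor with
\[\cO=\Oi\otimes\cK,\]
which is $KK$-equivalent to $\C$. One obstruction remains. An ideal $I$ is \emph{compactly contained} in $A$, written $I\Subset A$, if it lies in the ideal generated by $(h-\varepsilon)_+$ for some $h\in A_+$ and $\varepsilon>0$. For $A=C_0(X)$ these ideals correspond to the relatively compact open sets. A $*$-homomorphism carries such ideals into such ideals, while a $KK$-class need not. Hence the directed system
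\[\ind A=(I)_{I\Subset A},\]
regarded as an object of the ind-category $\Ind(KK)$, is a homotopy invariant of $A$. Our main theorem says that it is the only one.

\begin{thm}[$\equiv$ Theorems \ref{main} and \ref{classification}]\label{intro}
Let $A$ be a nuclear $C^*$-algebra and let $B$ be a $C^*$-algebra.
\begin{enumerate}
\item\label{i1} If $A$ is a suspension, there is an exact sequence
\[0\to{\lim_{I\Subset A}}^{\!1}\colim_{J\Subset B}KK(I,SJ)\to[A,B\otimes\cO]\to\lim_{I\Subset A}\colim_{J\Subset B}KK(I,J)\to0.\]
\item If $B$ is nuclear, then $SA\otimes\Oi$ and $SB\otimes\Oi$ are homotopy equivalent if and only if $\ind A\cong\ind B$ in $\Ind(KK)$.
\item Every sequence $E_1\to E_2\to\cdots$ of nuclear $C^*$-algebras and $KK$-classes is isomorphic to $\ind E$ for some nuclear $E$.
\end{enumerate}
\end{thm}

No simplicity, unit or universal coefficient theorem is assumed, and nothing is required of the maps or the homotopies. Statement \eqref{i1} holds for a wider class of algebras $A$, which we call strongly connective. The class is defined by a condition on the primitive ideal space, and it is the largest class of nuclear algebras for which the middle term is always a group.

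The theorem yields replacement functors of the kind sought in \cite{JJ} which never leave the nuclear $C^*$-algebras. Let $B^\sharp$ be the mapping cone of the character $B^+\to\C$ of the unitization.

\begin{thm}[$\equiv$ Theorem \ref{realizeKK}]
For nuclear $A$ and arbitrary $B$ one has
\[KK(A,B)\cong[S^2A,B^\sharp\otimes\cO].\]
If $\Prim B$ is compact, for instance if $B$ is unital or simple, then also $KK(A,B)\cong[SA,SB\otimes\cO]$.
\end{thm}

In general the ind-object is much finer than the $KK$-class. Each $KK$-equivalence class of nuclear algebras $A$ contains continuum many homotopy types of $SA\otimes\Oi$ (Example \ref{many}).

Two lines of earlier work are closest to ours. The first is the classification of purely infinite algebras. Phillips \cite{Phillips} described $KK(A,B)$, for simple nuclear $A$ and unital $B$, by homotopy classes of \emph{full} maps into $B\otimes\cO$. Kirchberg \cite{Kirchberg} and Gabe \cite{GabeMem} classified maps whose effect on ideals is prescribed, and Kirchberg and R{\o}rdam \cite{KR} studied homotopies which preserve all ideals. An ordinary homotopy moves ideals, and Theorem \ref{intro} identifies the part of the ideal structure that survives. The second line replaces $*$-homomorphisms by asymptotic morphisms \cite{CH}. There one obtains $KK(A,B)$ itself, and \cite{DL,DP,GabeAF} determine the nuclear algebras for which no suspension is needed; for $\Oi$-localization in that setting see \cite{Mahanta}. Asymptotic morphisms do not respect compact containment, so they do not see $\ind A$.

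The proof has two main steps. We first construct a null-homotopic $*$-homomorphism $\theta:A\to B\otimes\cO$ which is large enough to absorb every Kasparov module that respects compact containment. Absorption rewrites such a module as a pair of $*$-homomorphisms into $B\otimes\cO\otimes\cK^+$. An embedding $\cK^+\to\Oi$ then brings this pair back to $B\otimes\cO$. The absorption technique is that of Voiculescu and Kasparov \cite{Kasparov}, as developed in \cite{DE}. Using $\Oi$ to make room for an infinite repeat is the idea behind the existence theorems of \cite{Kirchberg,GabeMem}.

The article is organized as follows. Section \ref{indobject} introduces $\ind A$ and strongly connective algebras. Section \ref{filtered} computes a filtered version of $KK$-theory. Section \ref{domination} contains the absorption theorem and the construction of $\theta$, and Section \ref{building} uses them to turn filtered classes into $*$-homomorphisms. The main theorems and some examples are in Section \ref{both}.

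\section{The Ind-Object of a $C^*$-Algebra}\label{indobject}

Ideals are closed and two-sided. We use the following standard facts about a stable $C^*$-algebra $D$ without comment. The set $[A,D]$ is a commutative monoid under direct sum, and $[\alpha+\beta]=[\alpha]+[\beta]$ if $\alpha(A)\beta(A)=0$. Conjugation by an isometry of $M(D)$ is homotopic to $\id_D$. Two $*$-homomorphisms $\cK\to D$ are homotopic if they send $e_{11}$ to equivalent projections. We put $e=1\otimes e_{11}\in\cO$.

\begin{defn}[filtrations]
A \emph{filtration} of $A$ is a sequence of ideals
\[0=A(0)\subset A(1)\subset A(2)\subset\cdots\]
with dense union. It is \emph{bounded} if $A(n)\Subset A$ for all $n$. A linear map $\varphi:A\to B$ between filtered algebras is \emph{filtered} if $\varphi(A(n))\subset B(n)$ for all $n$.
\end{defn}

\begin{lemma}\label{bounded}\
\begin{enumerate}
\item\label{b1} Every $C^*$-algebra has a bounded filtration.
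\item\label{b2} Let $\varphi:A\to B$ be a $*$-homomorphism, let $I\Subset A$, and let $B(\bullet)$ be any filtration. Then $\varphi(I)\subset B(m)$ for some $m$.
\item\label{b3} If $B(\bullet)$ is bounded, then so are the filtrations $B(n)\otimes\cO$ of $B\otimes\cO$ and $C_0(-n,n)\otimes B(n)$ of $SB$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{b1} take the ideals generated by $(h-1/n)_+$, with $h$ strictly positive. For \eqref{b2}, let $I$ lie in the ideal generated by $(h-\varepsilon)_+$. For large $m$ we have $\|\varphi(h)+B(m)\|<\varepsilon$, so that $\varphi((h-\varepsilon)_+)\in B(m)$.

For \eqref{b3}, let $J$ lie in the ideal generated by $(h-\varepsilon)_+$. Since $\cO$ is simple, $J\otimes\cO$ lies in the ideal generated by $(h\otimes e-\varepsilon)_+$. If $f\in C_0(\R)_+$ equals $1$ on $[-n,n]$, then $C_0(-n,n)\otimes J$ lies in the ideal generated by $(f\otimes h-\varepsilon)_+$.
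\end{proof}

Taking $\varphi=\id$ shows that a bounded filtration is cofinal among the compactly contained ideals. It also shows that any sequence of compactly contained ideals lies termwise in a subsequence of a given bounded filtration. In particular, the bounded filtrations are directed by termwise inclusion. If $\Prim A$ is compact, every filtration reaches $A$, and so $A\Subset A$.

\begin{defn}[the ind-object]
Let $\ind A$ be the directed system of all ideals $I\Subset A$, viewed in the ind-category of Kasparov's category. A morphism $\ind A\to\ind B$ is thus an element of
\[\lim_{I\Subset A}\colim_{J\Subset B}KK(I,J).\]
We call $\ind A$ \emph{constant} if the canonical morphism from $\ind A$ to the one-term system $A$ is an isomorphism.
\end{defn}

By Lemma \ref{bounded}\eqref{b2} a $*$-homomorphism $\varphi$ induces a morphism $\ind\varphi$. The same lemma, applied to the filtration $C([0,1],B(m))$, shows that $\ind\varphi$ depends only on the homotopy class of $\varphi$. Since $\C e\subset\cO$ and $C_0(-n,n)\subset C_0(\R)$ are $KK$-equivalences, part \eqref{b3} gives natural isomorphisms
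\begin{equation}\label{indS}
\ind B\cong\ind{B\otimes\cO},\qquad\ind{SB}\cong S\ind B.
\end{equation}

We now describe the algebras which can serve as sources. Following \cite{DP,GabeAF}, a nuclear $C^*$-algebra is called \emph{connective} if it satisfies the conditions of the next theorem.

\begin{thm}[{\cite[Theorem A]{GabeAF}}]\label{connective}
For an exact $C^*$-algebra $A$ the following are equivalent: $\Prim A$ has no non-empty compact open subset; $A$ embeds into a contractible $C^*$-algebra; $A$ embeds into $C_0((0,1],\cO_2)$.
\end{thm}

\begin{defn}[strongly connective algebras]\label{strongly}
A $C^*$-algebra $A$ is \emph{strongly connective} if it is nuclear and has a bounded filtration such that $A/A(n)$ is connective for every $n\ge0$. We always equip $A$ with such a filtration.
\end{defn}

\begin{examples}\label{exconn}\
\begin{enumerate}
\item The suspension of a nuclear algebra $B$ is strongly connective. Indeed, the quotient of $SB$ by $C_0(-n,n)\otimes B(n)$ embeds into
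\[C_0\bigl(\R\setminus(-n,n),B\bigr)\oplus S\bigl(B/B(n)\bigr).\]
This embeds into a finite sum of cones.
\item\label{peano} Let $X$ be a compact, connected and locally connected metric space, and let $x\in X$. Then $C_0(X\setminus x)$ is strongly connective. Choose closed connected neighborhoods $X=F_0\supset F_1\supset\cdots$ of $x$ with intersection $\{x\}$, and use the ideals $C_0(X\setminus F_n)$. A compact open subset of $F_n\setminus x$ is open and closed in $F_n$, hence empty.
\item If $A$ is strongly connective, so is $A\otimes\cO$.
\end{enumerate}
\end{examples}

\section{On Filtered $KK$-Theory}\label{filtered}

Give $\N=\{1,2,\dots\}$ the topology whose non-trivial open sets are the segments $\{1,\dots,n\}$. A filtered $C^*$-algebra is the same thing as a $C^*$-algebra over this space. Kirchberg's group $KK(\N;A,B)$ is defined like $KK(A,B)$, using only those Kasparov modules $\mathcal E$ which satisfy $A(n)\mathcal E\subset\mathcal EB(n)$ for all $n$. For a $C^*$-algebra $E$, let $i_nE$ denote $E$ with the filtration which is $0$ below $n$ and $E$ from $n$ on. The condition on modules is vacuous for the target $i_1B$, so $KK(\N;A,i_1B)=KK(A,B)$.

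We need four properties of this theory. The first two are in \cite[Section 3]{MN}.
\begin{enumerate}
\item[(K1)] The category $KK(\N)$ is triangulated, and countable $c_0$-sums are coproducts. An extension which is exact at each level and has a filtered completely positive contractive section gives an exact triangle.
\item[(K2)] The functor $B\mapsto B(n)$ from $KK(\N)$ to $KK$ is exact, and restriction gives an isomorphism $KK(\N;i_nE,B)\cong KK(E,B(n))$.
\item[(K3)] For stable $D$, the group $KK(\N;A,D)$ is the set of homotopy classes of \emph{filtered pairs}. These are pairs of $*$-homomorphisms $\pi_0,\pi_1:A\to M(D)$ with $\pi_0(a)-\pi_1(a)\in D$ and $\pi_i(A(n))D\subset D(n)$. A homotopy is a filtered pair over $C([0,1],D)$. The class of a filtered $*$-homomorphism $\varphi$ is that of $(\varphi,0)$.
\item[(K4)] Let $\iota:I\to E$ be the inclusion of an ideal, with the induced filtration. If filtered $*$-homomorphisms $\psi_0,\psi_1:A\to E$ agree modulo $I$, then $\iota_*[\psi_0,\psi_1]=[\psi_0]-[\psi_1]$.
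\end{enumerate}
Property (K3) is the Cuntz picture; see \cite[Chapter 12]{GabeMem}. The usual passage from Kasparov modules to pairs \cite[17.6]{Blackadar} only adds zero representations and conjugates by unitaries, and both operations respect filtrations. For (K4), let $\psi_0$ and $\psi_1$ act on the ideal $\{f\in C([0,1],E):f(0)\in I\}$. This is a filtered homotopy between the two sides.

\begin{lemma}\label{generated}
Let $\mathcal T\subset KK(\N)$ be the smallest full triangulated subcategory which is closed under isomorphisms and countable sums and contains all objects $i_nE$. Then $\mathcal T$ contains every nuclear filtered algebra $A$.
\end{lemma}

\begin{proof}
Give $A(n)$ the filtration induced from $A$. The extension
\[0\to A(n-1)\to A(n)\to i_n\bigl(A(n)/A(n-1)\bigr)\to0\]
has a completely positive contractive section by nuclearity, and any section is filtered. By induction $A(n)\in\mathcal T$. Now consider the telescope
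\[T=\{f\in C([0,\infty],A):f(t)\in A(n)\text{ whenever }t\le n,\ n\ge0\},\]
and let $T(k)$ consist of the functions with values in $A(k)$. The maps $f\mapsto f(\min(\cdot,s))$, $s\in[0,\infty]$, form a filtered contraction of $T$.

Let $T_0$ be the kernel of evaluation at $\infty$. Choose an approximate unit of $A$ consisting of positive contractions $u_n\in A(n)$, $n\geq 0$, and interpolate it linearly. Then $a\mapsto(u_tau_t)_t$ is a filtered completely positive contractive section of $T\to A$. Hence $T_0\cong SA$ in $KK(\N)$. Evaluation at the positive integers gives an extension
\[0\to\bigoplus_{n\ge1}C_0\bigl((n-1,n),A(n)\bigr)\to T_0\to\bigoplus_{n\ge1}A(n)\to0,\]
for which linear interpolation is a section of the required kind. So $T_0$, and with it $A$, lies in $\mathcal T$.
\end{proof}

\begin{prop}\label{fiveterm}
For filtered $A$ and $B$ with $A$ nuclear there is an exact sequence, natural in $B$,
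\begin{multline*}
\prod_nKK\bigl(A(n),SB(n)\bigr)\xrightarrow{\ \partial\ }\prod_nKK\bigl(A(n),SB(n+1)\bigr)\to KK(\N;A,B)\\
\to\prod_nKK\bigl(A(n),B(n)\bigr)\xrightarrow{\ \partial\ }\prod_nKK\bigl(A(n),B(n+1)\bigr),
\end{multline*}
where $\partial(x)_n=x_n-x_{n+1}|_{A(n)}$.
\end{prop}

\begin{proof}
Put $P=\bigoplus_ni_nA(n)$ and $Q=\bigoplus_ni_{n+1}A(n)$. Define $d:Q\to P$ in $KK(\N)$ on the $n$th summand as the identity $i_{n+1}A(n)\to i_nA(n)$ minus the inclusion $i_{n+1}A(n)\to i_{n+1}A(n+1)$. The inclusions into $A$ define $p:P\to A$ with $pd=0$. Hence $p$ factors through a morphism $c:C\to A$, where $C$ is a cone of $d$. At level $m$ the maps $d$ and $p$ form the split exact sequence
\[0\to\bigoplus_{n<m}A(n)\to\bigoplus_{n\le m}A(n)\to A(m)\to0\]
in $KK$. Thus $c$ is an isomorphism at every level.

By (K2) a cone $C'$ of $c$ receives only zero morphisms from the objects $i_nE$, and therefore from all of $\mathcal T$. But $C'\in\mathcal T$ by Lemma \ref{generated}, so $C'=0$. Now apply $KK(\N;-,B)$ to the exact triangle formed by $Q\to P\to A$, and use (K1) and (K2).
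\end{proof}

\begin{defn}[bounded $KK$-theory]
For a nuclear algebra $A$ with a fixed bounded filtration and any $C^*$-algebra $B$, put
\[KK_b(A,B)=\colim_{B(\bullet)}KK(\N;A,B),\]
where the colimit runs over the bounded filtrations of $B$.
\end{defn}

By Lemma \ref{bounded}\eqref{b2} this is a functor of $B$. Moreover, every $*$-homomorphism $A\to B$, and every homotopy, is filtered for some bounded filtration of $B$. This gives a natural map
\begin{equation}\label{classmap}
\kappa:[A,B]\to KK_b(A,B),
\end{equation}
which is additive when $B$ is stable.

\begin{cor}\label{milnor}\
\begin{enumerate}
\item\label{m1} There is an exact sequence, natural in $B$,
\[0\to{\lim_{I\Subset A}}^{\!1}\colim_{J\Subset B}KK(I,SJ)\to KK_b(A,B)\to\lim_{I\Subset A}\colim_{J\Subset B}KK(I,J)\to0.\]
\item\label{m2} If $\ind B$ is constant, then the forgetful map $KK_b(A,B)\to KK(A,B)$ is an isomorphism.
\end{enumerate}
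\end{cor}

\begin{proof}
Take the colimit of the sequences of Proposition \ref{fiveterm} over the bounded filtrations of $B$. Any sequence of ideals $J_n\Subset B$ lies termwise in a single bounded filtration, so this colimit commutes with the four products. For example, the last two terms both become $\prod_n\colim_JKK(A(n),J)$. The kernel and cokernel of $\partial$ are then $\lim$ and $\lim^1$, which proves \eqref{m1}. For \eqref{m2}, map the colimit sequence to the sequence for $i_1B$ and apply the five lemma.
\end{proof}

\section{The Domination Property}\label{domination}

In this section $A$ is nuclear and $D$ is stable. Let $H=\ell^2\otimes D$ be the standard Hilbert module. Its compact operators form $D\otimes\cK$, and $D\otimes\cK^+$ is a subalgebra of its adjointable operators. Given $\theta:A\to D$, we write
\[\Theta=\theta\otimes1:A\to D\otimes\cK^+\]
for the infinite repeat of $\theta$ on $H$.

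\begin{defn}
A $*$-homomorphism $\theta:A\to D$ \emph{dominates} a $*$-homomorphism $\pi:A\to M(D)$ if
\begin{enumerate}
\item $d^*\pi(a)d\in\overline{D\theta(a)D}$ for all $a\in A_+$ and $d\in D$;
\item $\theta(A)w=0$ for some isometry $w\in M(D)$.
\end{enumerate}
\end{defn}

The first condition enters through the following result, which goes back to Kirchberg and R{\o}rdam.

\begin{thm}[{\cite[Theorem 3.3]{GabeO2}}]\label{HB}
Let $A$ be nuclear, let $\theta:A\to D$ be a $*$-homomorphism, and let $\rho:A\to D$ be completely positive. If $\rho(a)\in\overline{D\theta(a)D}$ for all $a\in A_+$, then $\rho$ is a point-norm limit of maps $a\mapsto\sum_{k=1}^mb_k^*\theta(a)b_k$ with $b_k\in D$.
\end{thm}

The next statement is a form of Voiculescu's theorem. We include the argument because neither $A$ nor $\theta$ is unital here.

\begin{prop}\label{absorb}
If $\theta$ dominates $\pi$, there is a norm-continuous path of unitaries $U_t:D\oplus H\to H$, $t\in[0,\infty)$, such that for every $a\in A$ the operator
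\[U_t\bigl(\pi(a)\oplus\Theta(a)\bigr)U_t^*-\Theta(a)\]
is compact for all $t$ and tends to $0$ in norm as $t\to\infty$.
\end{prop}

\begin{proof}
Let $\rho$ be the infinite repeat of $\pi$ on $H$. As $D$ is stable we have $H\cong D$, so we may regard $\rho$ as a map $A\to M(D)$. It is again dominated by $\theta$. Extend $\rho$ and $\Theta$ unitally to $A^+$.

We first claim that for $d\in D$, a finite set $F\subset A^+$ and $\varepsilon>0$ there is $\xi\in H$ with
\begin{equation}\label{vector}
\|\langle\xi,\Theta(a)\xi\rangle-d^*\rho(a)d\|<\varepsilon\qquad(a\in F).
\end{equation}
By linearity we may assume $F=F_0\cup\{1\}$ with $F_0\subset A$. Choose a positive contraction $u\in A$ with $uau$ close to $a$ for $a\in F_0$. Theorem \ref{HB} gives $\eta\in H$ such that $\langle\eta,\Theta(x)\eta\rangle$ is close to $d^*\rho(x)d$ for $x\in uF_0u\cup\{u^2\}$. Let $\zeta\in H$ have the single non-zero entry $w\,(d^*\rho(1-u^2)d)^{1/2}$. Then $\Theta(A)\zeta=0$, and $\xi=\Theta(u)\eta+\zeta$ satisfies
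\[\langle\xi,\Theta(a)\xi\rangle=\langle\eta,\Theta(uau)\eta\rangle\quad(a\in A),\qquad
\langle\xi,\xi\rangle=\langle\eta,\Theta(u^2)\eta\rangle+d^*\rho(1-u^2)d.\]
This proves the claim.

Next fix $F\ni1$ and $\varepsilon<1/2$. Choose finite sets $F\subset F_1\subset F_2\subset\cdots$ with dense union in $A^+$. A quasicentral approximate unit provides $f_n\in D_+$ with $\sum_nf_n^2=1$ strictly and $\|[f_n,\rho(a)]\|<2^{-n}\varepsilon$ for $a\in F_n$. Let $\xi_n$ satisfy \eqref{vector} for the data $(f_n,F_n,2^{-n}\varepsilon)$. The sum $\sum_n\langle\xi_n,\xi_n\rangle$ converges strictly, so $Vx=(\xi_nx)_n$ is an adjointable map $D\to\bigoplus_nH$. Identify $\bigoplus_n(H,\Theta)$ with $(H,\Theta)$. Then
\[V^*\Theta(a)V-\rho(a)=\sum_n\bigl(\langle\xi_n,\Theta(a)\xi_n\rangle-f_n\rho(a)f_n\bigr)+\sum_n[f_n,\rho(a)]f_n.\]
Both sums converge in norm for $a\in\bigcup_nF_n$. Hence the left side lies in $D$ for all $a\in A^+$, and it has norm less than $2\varepsilon$ for $a\in F$.

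Replace $V$ by $V(V^*V)^{-1/2}$, and let $F$ grow and $\varepsilon$ shrink. We obtain isometries $W_0,W_1,\dots$ for which $\Delta_k(a)=W_k^*\Theta(a)W_k-\rho(a)$ is compact and tends to $0$. The operator $X=\Theta(a)W_k-W_k\rho(a)$ satisfies
\[X^*X=\Delta_k(a^*a)-\Delta_k(a^*)\rho(a)-\rho(a^*)\Delta_k(a),\]
so it too is compact and tends to $0$. Since $\Theta$ has infinite multiplicity, we can arrange that the $W_k$ have mutually orthogonal ranges. The isometries
\[W_{k+s}=\sqrt{1-s}\,W_k+\sqrt s\,W_{k+1}\qquad(0\le s\le1)\]
then form a continuous path with the same two properties.

Finally regard $\rho$ as acting on $H$ again, and let $R:D\oplus H\to H$ be the shift, a unitary which intertwines $\pi\oplus\rho$ with $\rho$. The unitaries
\[U_t(x,\eta)=W_tR(x,W_t^*\eta)+(1-W_tW_t^*)\eta\]
have the required properties.
\end{proof}

We now construct the dominating map. If $B$ is non-unital, there need not be any $*$-homomorphism $A\to B\otimes\cO$ which sends all non-zero elements to full elements. We instead add up infinitely many maps, each of which sees a smaller quotient of $A$ and covers a larger ideal of $B$.

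\begin{prop}\label{theta}
Let $A$ be strongly connective, let $B(\bullet)$ be a bounded filtration of $B$, and put $D=B\otimes\cO$ and $D(n)=B(n)\otimes\cO$. There is a null-homotopic $*$-homomorphism $\theta:A\to D$ which dominates every $\pi:A\to M(D)$ with $\pi(A(n))D\subset D(n)$ for all $n$. The corresponding statement holds over $C([0,1],D)$ for the constant map with value $\theta$.
\end{prop}

\begin{proof}
Fix $n\ge0$. By Theorem \ref{connective} the algebra $A/A(n)$ embeds into the cone over $\cO_2$, and this cone embeds into $\cO$ by Kirchberg's embedding theorem \cite{KP}. Contracting the cone gives a $*$-homomorphism
\[\sigma_n:A\to A/A(n)\to C_0(0,1]\otimes\cO\]
whose value $\sigma_n^1:A\to\cO$ at the point $1$ has kernel $A(n)$.

The ideal $B(n+1)$ lies in the ideal generated by an element $g_n=(h-\varepsilon)_+$. Functional calculus gives a positive contraction $h_n\in B$ with $h_ng_n=g_n$. For $s\in[0,1]$, let $\theta_n^s:A\to D$ be the composite of $\sigma_n$ with the map $f\otimes x\mapsto f(sh_n)\otimes x$. This is a homotopy with $\theta_n^0=0$, and
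\begin{equation}\label{thetan}
\|\theta_n^s(a)\|\le\|a+A(n)\|,\qquad\theta_n^1(a)(g_n\otimes1)=g_n\otimes\sigma_n^1(a).
\end{equation}
Choose isometries $w,v_0,v_1,\dots\in M(D)$ with orthogonal ranges, and put
\[\theta^s(a)=\sum_{n\ge0}v_n\theta_n^s(a)v_n^*.\]
By the first part of \eqref{thetan} the sum converges in norm, uniformly in $s$. So $\theta=\theta^1$ is a null-homotopic $*$-homomorphism, and $\theta(A)w=0$. Since $\cO$ is simple, the second part shows that
\[D(n+1)\subset\overline{D\theta(a)D}\qquad\text{whenever }a\notin A(n).\]

Now let $\pi$ be as in the statement and let $a\ne0$. If $a\in A(n+1)\setminus A(n)$, then $d^*\pi(a)d\in D(n+1)$. If $a$ lies in no $A(n)$, then $\theta(a)$ is full in $D$. In both cases $d^*\pi(a)d\in\overline{D\theta(a)D}$. The same argument applies to the filtration $C([0,1],D(n))$.
\end{proof}

\section{Building $*$-Homomorphisms from Filtered Pairs}\label{building}

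Throughout this section $A$ is strongly connective and $D=B\otimes\cO$. We only use bounded filtrations of $D$ of the form $B(n)\otimes\cO$. By Lemma \ref{bounded} these are cofinal.

\begin{notation}\label{jmap}
Fix an isomorphism $\nu:\Oi\otimes\Oi\to\Oi$ \cite{KP}. Every unital endomorphism of $\Oi$ is homotopic to the identity \cite[Theorem 2.2]{DW}, so this holds for $x\mapsto\nu(x\otimes1)$. Embed $\cK^+$ unitally into $\Oi$ by $e_{kl}\mapsto s_ks_l^*$, where the $s_k$ are the generating isometries. Together with $\nu$ this gives a $*$-homomorphism $\cO\otimes\cK^+\to\cO$. Tensoring with $B$ we obtain
\[j:D\otimes\cK^+\to D.\]
The endomorphism $x\mapsto j(x\otimes e_{11})$ differs from $x\mapsto j(x\otimes1)$ by conjugation with an isometry of $M(\cO)$. It is therefore homotopic to $\id_D$. The homotopy acts only on the factor $\cO$, so it is filtered.
\end{notation}

We will use the following consequence twice. If $\varphi:A\to D$ is a $*$-homomorphism and $U:D\oplus H\to H$ is a unitary, then $\Ad U\circ(\varphi\oplus0)$ is homotopic to $\varphi\otimes e_{11}$ as a map into $D\otimes\cK$. Indeed, under $H\cong D$ both are conjugates of $\varphi$ by isometries. Hence
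\begin{equation}\label{corner}
[\,j\circ\Ad U\circ(\varphi\oplus0)\,]=[\varphi]\quad\text{in }[A,D].
\end{equation}

\begin{lemma}\label{group}
The monoid $[A,D]$ is a group.
\end{lemma}

\begin{proof}
Given $\varphi:A\to D$, choose a bounded filtration of $D$ for which $\varphi$ is filtered. Take $\theta$ from Proposition \ref{theta} and $U_t$ from Proposition \ref{absorb}. The maps $\Ad U_t\circ(\varphi\oplus\Theta)$ take values in $D\otimes\cK^+$ and converge pointwise to $\Theta$, which is null-homotopic there. So the sum of the two orthogonal maps
\[\alpha=\Ad U_0\circ(\varphi\oplus0),\qquad\beta=\Ad U_0\circ(0\oplus\Theta)\]
from $A$ to $D\otimes\cK^+$ is null-homotopic. By \eqref{corner} we get $[\varphi]+[j\beta]=0$.
\end{proof}

\begin{construct}\label{delta}
Fix a bounded filtration of $D$ and a map $\theta$ as in Proposition \ref{theta}. Let $(\pi_0,\pi_1)$ be a filtered pair. Call a unitary $U:D\oplus H\to H$ \emph{adapted} if $\Ad U\circ(\pi_1\oplus\Theta)$ agrees with $\Theta$ modulo compact operators. Adapted unitaries exist by Proposition \ref{absorb}. Since $\pi_0-\pi_1$ takes compact values, both
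\[\psi_i=\Ad U\circ(\pi_i\oplus\Theta),\qquad i=0,1,\]
are $*$-homomorphisms $A\to D\otimes\cK^+$. We put
\[\delta(\pi_0,\pi_1)=[j\psi_0]-[j\psi_1]\in[A,D].\]
\end{construct}

\begin{lemma}\label{welldefined}
Construction \ref{delta} defines a map $\delta:KK(\N;A,D)\to[A,D]$. It sends the class of a filtered $*$-homomorphism $\varphi$ to the homotopy class of $\varphi$.
\end{lemma}

\begin{proof}
Let $U'$ be a second adapted unitary, giving maps $\psi_0',\psi_1'$. Then $v=U'U^*$ commutes with $\Theta(A)$ modulo compact operators, and $\psi_i'=\Ad v\circ\psi_i$. Conjugating by scalar rotation matrices joins $v\oplus1$ to $1\oplus v$ through unitaries $v_s$ which commute with $(\Theta\oplus\Theta)(A)$ modulo compact operators. Thus $\Ad v_s\circ(\psi_0\oplus\psi_1)$ is a homotopy in $M_2(D\otimes\cK^+)$ from $\psi_0'\oplus\psi_1$ to $\psi_0\oplus\psi_1'$. Applying $j$ gives
\[[j\psi_0']+[j\psi_1]=[j\psi_0]+[j\psi_1'].\]
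So $\delta(\pi_0,\pi_1)$ does not depend on $U$.

Given a homotopy of filtered pairs, carry out the construction over $C([0,1],D)$ with the constant map $\theta$. An adapted unitary restricts to adapted unitaries at the endpoints, and the maps $j\psi_0$ and $j\psi_1$ are homotopies. By (K3), $\delta$ descends to $KK(\N;A,D)$.

For the pair $(\varphi,0)$, the map $\psi_0$ is the orthogonal sum of $\psi_1$ and $\Ad U\circ(\varphi\oplus0)$. Hence $\delta(\varphi,0)=[\varphi]$ by \eqref{corner}.
\end{proof}

\begin{prop}\label{bijection}
The map $\kappa:[A,D]\to KK_b(A,D)$ of \eqref{classmap} is an isomorphism.
\end{prop}

\begin{proof}
Suppose $\kappa[\varphi]=\kappa[\varphi']$. Then there is a bounded filtration of $D$ for which $\varphi$ and $\varphi'$ are filtered and have the same class in $KK(\N;A,D)$. Applying $\delta$ gives $[\varphi]=[\varphi']$.

For surjectivity, let $x\in KK_b(A,D)$ be represented by a pair $(\pi_0,\pi_1)$ which is filtered for $D(\bullet)$. Form $\theta$, $\psi_0$ and $\psi_1$ as in Construction \ref{delta}. Choose a bounded filtration $D'(\bullet)$ such that $D'(n)$ contains both $D(n)$ and $\theta(A(n))$. For $a\in A(n)$, the operators $\psi_i(a)$ and $\Theta(a)$ map $H$ into $HD'(n)$. Their compact difference therefore lies in $D'(n)\otimes\cK$. Thus $\psi_0$ and $\psi_1$ are filtered for the filtration $D'(n)\otimes\cK^+$.

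We now compute in $KK(\N)$ with these larger filtrations. The pair $(\psi_0,\psi_1)$ arises from $(\pi_0,\pi_1)$ by adding the degenerate pair $(\Theta,\Theta)$ and conjugating by a unitary. As a pair over $D\otimes\cK$ it therefore represents $c_*[\pi_0,\pi_1]$, where $c(d)=d\otimes e_{11}$. Let $\iota:D\otimes\cK\to D\otimes\cK^+$ be the inclusion. By (K4) and Notation \ref{jmap},
\[[j\psi_0]-[j\psi_1]=(j\iota c)_*[\pi_0,\pi_1]=[\pi_0,\pi_1].\]
Since $\kappa$ is additive, $\kappa(\delta(\pi_0,\pi_1))=x$.
\end{proof}

\section{The Main Theorems}\label{both}

We can now compute the homotopy sets.

\begin{thm}\label{main}
Let $A$ be a nuclear $C^*$-algebra. The monoid $[A,B\otimes\cO]$ is a group for every $B$ if and only if $A$ is strongly connective. In that case there is an exact sequence
\[0\to{\lim_{I\Subset A}}^{\!1}\colim_{J\Subset B}KK(I,SJ)\to[A,B\otimes\cO]\to\lim_{I\Subset A}\colim_{J\Subset B}KK(I,J)\to0\]
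in which the surjection sends $[\varphi]$ to $\ind\varphi$. It is natural for $*$-homomorphisms $B\otimes\cO\to B'\otimes\cO$.
\end{thm}

\begin{proof}
For strongly connective $A$, combine Lemma \ref{group}, Proposition \ref{bijection} and Corollary \ref{milnor}\eqref{m1} for $B\otimes\cO$, and use \eqref{indS}.

For the converse take $B=A\otimes\cO_2$. The projection $1\otimes e\in\cO_2\otimes\cO$ is equivalent to the sum of two copies of itself. Hence the class of $a\mapsto a\otimes1\otimes e$ is idempotent in the group $[A,B\otimes\cO]$, and so it is zero. Let
\[\Phi:A\to C_0(0,1]\otimes A\otimes\cO_2\otimes\cO\]
be a null-homotopy, and let $A(\bullet)$ be any bounded filtration. Let $I_n$ be the kernel of the map from $A$ to $C_0(0,1]\otimes(A/A(n))\otimes\cO_2\otimes\cO$ induced by $\Phi$. Evaluation at $1$ shows that $I_n\subset A(n)$. The norm of $a+I_n$ is that of the image of $\Phi(a)$, which tends to $0$. So the $I_n$ form a bounded filtration. Each $A/I_n$ embeds into a cone and is therefore connective.
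\end{proof}

For suspensions the factor $\cK$ can be dropped.

\begin{lemma}\label{dropK}
The corner embedding $S\Oi\to S\cO$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let $\alpha:\Oi\to\cO$ be the corner embedding, and define $\beta:\cO\to\Oi$ by $\beta(x\otimes e_{kl})=\nu(x\otimes s_ks_l^*)$. The two maps $\cK\to\cO$ which send $e_{kl}$ to $s_ks_l^*\otimes e_{11}$ and to $1\otimes e_{kl}$ are homotopic. Hence $\alpha\beta$ is homotopic to $\nu(\cdot\otimes1)\otimes\id_\cK$, and so to the identity.

On the other hand $\beta\alpha(x)=\nu(x\otimes p)$ with $p=s_1s_1^*$. The $*$-homomorphisms $C_0(\R)\to S\Oi$ given by $f\mapsto f\otimes p$ and $f\mapsto f\otimes1$ correspond to the loops $z\mapsto zp+1-p$ and $z\mapsto z1$ in the unitary group of $\Oi$. These are homotopic, because $\pi_1(U(\Oi))\to K_0(\Oi)$ is an isomorphism \cite{Zhang} and $[p]=[1]$. So $S(\beta\alpha)$ is homotopic to the suspension of $\nu(\cdot\otimes1)$, and hence to the identity.
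\end{proof}

\begin{thm}\label{classification}\
\begin{enumerate}
\item\label{c1} Let $A$ and $B$ be strongly connective. Every morphism $\ind A\to\ind B$ is induced by a $*$-homomorphism $\varphi:A\otimes\cO\to B\otimes\cO$. Such a $\varphi$ is a homotopy equivalence if and only if $\ind\varphi$ is an isomorphism.
\item\label{c2} Let $A$ and $B$ be nuclear. Then $SA\otimes\Oi$ and $SB\otimes\Oi$ are homotopy equivalent if and only if $\ind A\cong\ind B$.
\item\label{c3} Every sequence $E_1\to E_2\to\cdots$ of nuclear algebras in $KK$ is isomorphic to $\ind E$ for some strongly connective $E$.
\end{enumerate}
\end{thm}

\begin{proof}
The first claim of \eqref{c1} is Theorem \ref{main} for the source $A\otimes\cO$. Homotopy equivalences induce isomorphisms. Conversely, suppose that $\ind\varphi$ is an isomorphism. By Theorem \ref{main} and the five lemma,
\[\varphi_*:[C,A\otimes\cO]\to[C,B\otimes\cO]\]
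is bijective for every strongly connective $C$. Taking $C=B\otimes\cO$ gives $\psi$ with $\varphi\psi\simeq\id$. Then $\varphi\psi\varphi\simeq\varphi$, and taking $C=A\otimes\cO$ gives $\psi\varphi\simeq\id$.

Statement \eqref{c2} follows from \eqref{c1} for $SA$ and $SB$, together with Lemma \ref{dropK}, \eqref{indS} and the invertibility of suspension in $KK$.

For \eqref{c3}, recall that every nuclear $C^*$-algebra is $KK$-equivalent to a stable Kirchberg algebra, and that every $KK$-class between stable Kirchberg algebras comes from an injective $*$-homomorphism \cite[Chapter 8]{Rordam}. So we may assume that the sequence consists of inclusions of simple algebras, and that $E_1$ contains a non-zero projection $p$. Let $E_\infty$ be the inductive limit, and put
\[T=\{f\in C_0(\R,E_\infty):f(t)\in E_n\text{ whenever }t\le n,\ n\ge1\}.\]
This is a $C_0(\R)$-algebra whose fibers are among the $E_n$, so it is nuclear. Let $T(n)$ consist of the functions vanishing outside $(-n,n)$. Choose $g\in C_0(\R)_+$ equal to $1$ on $[-n,n]$. Every irreducible representation of $T$ factors through a fiber, and the fibers are simple. Hence any such representation which kills $(gp-\frac12)_+$ also kills $T(n)$. It follows that $T(\bullet)$ is a bounded filtration.

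The quotient of $T(n)$ by the ideal $C_0((n-1,n),E_n)$ is contracted by the maps $f\mapsto f(\min(\cdot,s))$, $-n\le s\le n-1$. So the first of the inclusions
\[C_0\bigl((n-1,n),E_n\bigr)\subset T(n)\subset SE_n\]
is a $KK$-equivalence. The composite is one as well, and hence so is the second inclusion. The second inclusions commute with the connecting maps, so $\ind T\cong(SE_n)_n$. By \eqref{indS} and Bott periodicity, $E=ST$ is as required.
\end{proof}

Since $S^2\ind A\cong\ind A$, Bott periodicity is realized by actual homotopy equivalences.

\begin{cor}
If $A$ is strongly connective, then $A\otimes\cO\simeq S^2A\otimes\cO$. If $A$ and $B$ are nuclear and $S^kA\otimes\cO\simeq S^kB\otimes\cO$ for some $k$, then already $SA\otimes\Oi\simeq SB\otimes\Oi$.
\end{cor}

We now return to the realization of $KK$-groups as homotopy sets. Write $\chi:B^+\to\C$ for the character with kernel $B$, so that
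\[B^\sharp=\{(b,f)\in B^+\oplus C_0(0,1]:f(1)=\chi(b)\}.\]

\begin{thm}\label{realizeKK}\
\begin{enumerate}
\item\label{r1} If $\ind B$ is constant, then $[A,B\otimes\cO]\to KK(A,B)$ is an isomorphism for all strongly connective $A$. For nuclear $B$ the converse holds.
\item\label{r2} For nuclear $A$ and arbitrary $B$ there is a natural isomorphism
\[KK(A,B)\cong[S^2A,B^\sharp\otimes\cO].\]
If $\Prim B$ is compact, then also $KK(A,B)\cong[SA,SB\otimes\cO]$.
\item\label{r3} The Kasparov category of nuclear $C^*$-algebras is equivalent to the full subcategory of the homotopy category on the algebras $S^2B^\sharp\otimes\cO$ with $B$ nuclear.
\end{enumerate}
\end{thm}

\begin{proof}
The first claim of \eqref{r1} follows from Proposition \ref{bijection} and Corollary \ref{milnor}\eqref{m2}. For the converse take $A=S^2E$, where $E$ is a Kirchberg algebra. Then $\ind A$ is constant, so Theorem \ref{main} and the hypothesis show that
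\[\colim_{J\Subset B}KK(E,J)\to KK(E,B)\]
is bijective. Up to $KK$-equivalence $E$ is an arbitrary nuclear algebra. An ind-object of the nuclear part of $KK$ is determined by the functor which it represents there, so $\ind B$ is constant.

For \eqref{r2}, the inclusion $B\to B^\sharp$ is a $KK$-equivalence because $\chi$ splits. Put $h=(1,t\mapsto t)\in B^\sharp$. The ideals generated by $(h-\frac1{n+1})_+$, $n\ge1$, form a bounded filtration whose quotients are cones. Thus $\ind{B^\sharp}$ is constant, and \eqref{r1} applies to $S^2A$ and $B^\sharp$. If $\Prim B$ is compact, then $\ind B$ is constant, and so is $\ind{SB}$ by \eqref{indS}.

Finally, the algebras in \eqref{r3} are strongly connective, have constant ind-objects, and represent all nuclear $KK$-equivalence classes. So \eqref{r3} follows from \eqref{r1}.
\end{proof}

\begin{examples}
Let $X$ and $Y$ be connected finite simplicial complexes with base vertices $x$ and $y$. In Example \ref{exconn}\eqref{peano} we can take the $F_n$, $n\geq1$, to be cones with vertex $x$, which shows that $\ind{C_0(X\setminus x)}$ is constant. By Theorem \ref{classification} and the universal coefficient theorem,
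\[C_0(X\setminus x)\otimes\cO\simeq C_0(Y\setminus y)\otimes\cO\quad\Longleftrightarrow\quad\widetilde K^*(X)\cong\widetilde K^*(Y).\]
The connective information of \cite{DM} has disappeared.
\end{examples}

\begin{examples}\label{many}
The algebras $c_0$ and $c_0^+$ are $KK$-equivalent. However, $\ind{c_0}=(\C^n)_n$, while $\ind{c_0^+}$ is constant. The identity of $c_0^+$ does not factor in $KK$ through any $\C^n$, because $K_0(c_0^+)$ has infinite rank. So $S^kc_0\otimes\cO$ and $S^kc_0^+\otimes\cO$ are not homotopy equivalent for any $k$, although for $k\geq1$ they are shape equivalent \cite{DadShape}.

More generally, for a set $P$ of primes choose a nuclear algebra $M_P$ in the bootstrap class with $K_0(M_P)=\bigoplus_{p\in P}\Z/p$ and $K_1(M_P)=0$. Apply Theorem \ref{classification}\eqref{c3} to the algebras $\bigoplus_{k\ge n}M_P$ and the projections between them. The resulting algebra $A_P$ is an inductive limit of nuclear bootstrap algebras and has zero $K$-theory, so it is $KK$-equivalent to $0$. Let $E$ be any Kirchberg algebra. The kernel of the map of ind-groups
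\[K_0\ind{E\oplus A_P}\to K_0(E\oplus A_P)\]
has non-zero $p$-torsion exactly when $p\in P$. The algebras $S(E\oplus A_P)\otimes\Oi$ are therefore all $KK$-equivalent to $SE$, and no two of them are homotopy equivalent.
\end{examples}

\begin{remark}
Ind-objects were added formally to Kasparov's category in \cite{BEL}, in order to accommodate non-separable algebras. Theorem \ref{classification} shows that the countable nuclear ones are already present among separable $C^*$-algebras, as homotopy types. We do not treat non-nuclear sources. Nuclearity was used in Lemma \ref{generated}, in Theorem \ref{HB}, and for the embeddings in Proposition \ref{theta}.
\end{remark}

\end{document}
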